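\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator*{\esssup}{ess\,sup}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\bL}{\mathbf L}
\newcommand{\eps}{\varepsilon}
\newcommand{\wto}{\rightharpoonup}

\begin{document}

\title{\bf Exact Asymptotics for Homotopy Classes\\ of Lipschitz Maps into Spheres}
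\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\renewcommand{\thefootnote}{}
\footnotetext{2020 \emph{Mathematics Subject Classification}. Primary 53C23; Secondary 49J45, 55Q25, 55Q55.}
\footnotetext{\emph{Key words and phrases.} Quantitative homotopy theory, Lipschitz constant, Hopf invariant, Gamma-convergence.}}

\begin{abstract}
Let $m\ge2$, let $Y$ be the sphere $S^m$ with any Riemannian metric, and let $\Theta$ be an $m$-form on $Y$ of integral one. Let $X$ be a closed Riemannian $n$-manifold, where $m$ is odd or $n\le 2m-1$. We show that $\Lip(f)/L$, viewed as a functional of the form $L^{-m}f^*\Theta$ on $X$, $\Gamma$-converges as $L\to\infty$ to
\[
\Psi(\omega):=\esssup_{x\in X}N_n(\omega(x)),
\]
where $N_n$ is given by a cell formula. This yields asymptotically exact answers to two problems of Gromov whose known solutions determine only orders of magnitude. First, for every even $m$, the number of homotopy classes of $L$-Lipschitz maps $S^{2m-1}\to S^m$ is asymptotic to $cL^{2m}$, with $c$ given by a variational problem. A similar law holds for every $X$ with $n\le 2m-2$. Second, if $n\ge m$ and either $m$ is odd or $n\le2m-2$, then homotopic $L$-Lipschitz maps $S^n\to S^m$ are homotopic through $(1+o(1))L$-Lipschitz maps. The last statement fails for some metrics when $(n,m)=(3,2)$.
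\end{abstract}

\tableofcontents

\section{Introduction}

Let $X$ and $Y$ be closed connected Riemannian manifolds, and let $[X,Y]$ be the set of homotopy classes of maps from $X$ to $Y$. The \emph{Lipschitz norm} of $a\in[X,Y]$ and the \emph{growth function} of $[X,Y]$ are
\[
\|a\|:=\inf\{\Lip(f):f\in a\}\quad\text{and}\quad G(L):=\#\{a\in[X,Y]:\|a\|\le L\}.
\]
Quantitative homotopy theory grew out of two problems of Gromov \cite{g78,g99a,g99b}; see also \cite[Section 3.1]{p25}.
\begin{enumerate}[(A)]
\item Determine the asymptotic behavior of $G(L)$ as $L\to\infty$.
\item Determine how large $L'$ must be for any two homotopic $L$-Lipschitz maps to be homotopic through $L'$-Lipschitz maps.
\end{enumerate}

For maps $S^n\to S^m$, the function $G$ is unbounded in only two cases. One is $n=m$, where the degree is the only invariant; this case is treated in \cite[Chapter 2]{g99a}. The other is $n=2m-1$ with $m$ even, where Gromov \cite{g78} used the Hopf invariant to show that $G(L)$ lies between two positive multiples of $L^{2m}$. Guth \cite{gu08} studied how such bounds depend on the metric of the domain. For simply connected targets, Manin and Weinberger \cite{mw20} proved that $G$ is bounded by a polynomial, and they found a domain with $G(L)$ of order $L^8\log L$ for the target $S^4$. Further orders of growth were obtained in \cite{m20,bm22,bgm24}.

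As for (B), Nabutovsky and Rotman \cite{nr13} showed that $L'=L+C$ suffices for loops in a simply connected manifold. For domains of higher dimension, the bound $L'=CL$ was proved by Ferry and Weinberger \cite{fw13} for targets whose relevant homotopy groups are finite. Chambers, Dotterrer, Manin, and Weinberger \cite{cdmw18} proved it for a class that includes the target $S^m$ when $m$ is odd or $\dim X\le2m-2$. Linear bounds in other situations appear in \cite{cmw18,b18,m19,bm22}. Block, Manin, and Weinberger \cite{bmw25} recently extended such results to families of maps. They point out that, apart from loop spaces and nonpositively curved targets, the available results concern $\log\Lip$ up to a bounded error.

Thus, for spheres, the known results give orders of magnitude. The constructions behind them lose a fixed factor whenever maps are composed or pasted together. To our knowledge, they leave open whether $G(L)/L^{2m}$ converges for maps $S^{2m-1}\to S^m$, and whether the constant in $L'=CL$ can be taken close to one. In this article we settle both questions by finding the $\Gamma$-limit of the Lipschitz constant.

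From now on, $m\ge2$, $Y$ is $S^m$ with an arbitrary Riemannian metric, and $\Theta$ is a smooth $m$-form with $\int_Y\Theta=1$. We call a dimension $n$ \emph{admissible} if $m$ is odd or $n\le2m-1$. The \emph{Hopf case} is the case where $m$ is even and $n=2m-1$. For an open subset $U$ of a Riemannian manifold, $\cZ(U)$ denotes the space of closed $m$-forms with coefficients in $L^\infty(U)$, and $\wto$ denotes weak-$*$ convergence in $L^\infty$. For $f:U\to Y$ and $L>0$, we write
\[
J_Lf:=L^{-m}f^*\Theta .
\]

\begin{definition}\label{def-cell}
Let $Q_0:=(-\frac12,\frac12)^n$. For a constant $m$-form $\xi$ on $\R^n$, set
\[
N_n(\xi):=\inf\liminf_{j\to\infty}\frac{\Lip(f_j)}{L_j},
\]
where the infimum runs over all $L_j\to\infty$ and all Lipschitz maps $f_j:Q_0\to Y$ with $J_{L_j}f_j\wto\xi$.
\end{definition}

The function $N_n$ is lower semicontinuous and orthogonally invariant (Lemma \ref{lem-basic}). Hence, for $\omega\in\cZ(U)$ with $\dim U=n$, we may define
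\[
\Psi(\omega):=\esssup_{x\in U}N_n(\omega(x)).
\]
All our results rest on the following theorem.

\begin{theorem}\label{thm-gamma}
Let $X$ be a closed connected Riemannian manifold of admissible dimension $n\ge m$. Let $\omega\in\cZ(X)$ and $L_j\to\infty$.
\begin{enumerate}[{\rm(i)}]
\item If $f_j:X\to Y$ are Lipschitz and $J_{L_j}f_j\wto\omega$, then $\liminf_{j}\Lip(f_j)/L_j\ge\Psi(\omega)$.
\item Let $a_j\in[X,Y]$ satisfy $L_j^{-m}a_j^*[\Theta]\to[\omega]$ in $H^m(X;\R)$. Then there are Lipschitz maps $f_j:X\to Y$ with $f_j^*[\Theta]=a_j^*[\Theta]$, $J_{L_j}f_j\wto\omega$, and $\limsup_j\Lip(f_j)/L_j\le\Psi(\omega)$. Outside the Hopf case, one can take $f_j\in a_j$.
\end{enumerate}
\end{theorem}

Let $m$ be even and $X=S^{2m-1}$. For $\omega=d\alpha\in\cZ(X)$, put $\cH(\omega):=\int_X\alpha\wedge\omega$. By Whitehead's formula, $H([f]):=\cH(f^*\Theta)$ is the Hopf invariant. It is a homomorphism on $\pi_{2m-1}(Y)$ with finite kernel \cite{s53} and with image $e\Z$ for some $e\ge1$. Our first application solves (A) in this case.

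\begin{theorem}\label{thm-hopf}
Let $m$ be even, and let $X$ be $S^{2m-1}$ with any Riemannian metric. Then
\[
h_\pm:=\max\{\pm\cH(\omega):\omega\in\cZ(X),\ \Psi(\omega)\le1\}
\]
exist and belong to $(0,\infty)$, and $|H(a)|/\|a\|^{2m}\to h_\pm$ as $H(a)\to\pm\infty$. Consequently,
\[
\lim_{L\to\infty}\frac{G(L)}{L^{2m}}=\frac{\#\ker H}{e}\,(h_++h_-).
\]
\end{theorem}

If $n\le2m-2$, then $[X,Y]$ is an abelian group, and $a\mapsto a^*[\Theta]$ is a homomorphism with finite kernel $\mathcal K$ onto a lattice $\mathcal L$ of full rank in $H^m(X;\R)$; see \cite{sp49,s53}. In this range we solve (A) for every domain. No novelty is claimed for $n=m$.

\begin{theorem}\label{thm-stable}
Let $X$ be a closed connected Riemannian manifold with $m\le\dim X\le2m-2$ and $b:=\dim H^m(X;\R)\ge1$. Then $\Phi(c):=\inf\{\Psi(\omega):[\omega]=c\}$ is continuous on $H^m(X;\R)$, homogeneous of degree $1/m$, and positive for $c\ne0$. Moreover, $\|a\|/\Phi(a^*[\Theta])\to1$ as $a^*[\Theta]\to\infty$, and
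\[
\lim_{L\to\infty}\frac{G(L)}{L^{mb}}=\#\mathcal K\,\frac{\vol\{\Phi\le1\}}{\vol(H^m(X;\R)/\mathcal L)}.
\]
\end{theorem}

The last application solves (B) with the best possible constant, in the range of dimensions covered by \cite{cdmw18}.

\begin{theorem}\label{thm-homotopy}
Let $X$ be $S^n$ with any Riemannian metric, where $n\ge m$ and either $m$ is odd or $n\le2m-2$. For every $\eps>0$ there is $L_0$ such that, if $L\ge L_0$, any two homotopic $L$-Lipschitz maps $X\to Y$ are homotopic through $(1+\eps)L$-Lipschitz maps.
\end{theorem}

\begin{remark}
The restriction on $n$ in Theorem \ref{thm-homotopy} cannot be dropped. By Proposition \ref{prop-berger}, the conclusion fails for maps from some Berger spheres to the round $S^2$. We do not evaluate $N_n$, and we obtain no rates of convergence.
\end{remark}

The outline of our proof is a familiar one in $\Gamma$-convergence. The lower bound comes from a blow-up, as in Fonseca and M\"uller \cite{fm92}. The upper bound comes from pasting together rescaled solutions of the cell problem. The version used here, in which the density is itself defined as a $\Gamma$-liminf at a constant datum, appears in the work of Nguyen \cite{n11} and of Lin, Yang, Yang, Yuan, and Zhang \cite{lyyyz26} on nonlocal functionals. Weak limits of rescaled pull-backs were used for Lipschitz bounds by Berdnikov and Manin \cite{bm22}. For a supremum, however, a set of small measure cannot be neglected, and this causes two difficulties.

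The first is that known pasting methods multiply the Lipschitz constant by a fixed factor in the transition layer. We cancel this factor by composing with an almost $1$-Lipschitz diffeomorphism whose differential is tiny on the preimage of the layer. That diffeomorphism is built from corrugations in the spirit of Nash \cite{n54} and Kuiper \cite{k55}.

The second is that $\{N_n\le1\}$ is not known to be convex when $n\ge m+2$. This range includes the Hopf case for every even $m\ge4$. So we cannot mollify $\omega$, and approximation by constants leaves an exceptional set of small measure and unknown shape. We stretch this set in one direction by solving a Monge--Amp\`ere equation. There the form then almost depends on only $n-1$ variables, and we conclude by induction on $n$. Other ways of stretching small sets by Lipschitz maps can be found in \cite{acp05,fk19,dm26}.

The article proceeds as follows. Section \ref{sec-pre} contains the basic facts on closed forms and on the cell function. Section \ref{sec-inf} proves the $\Gamma$-liminf inequality. In Section \ref{sec-glue} we paste maps without loss, and in Section \ref{sec-sup} we prove the $\Gamma$-limsup inequality. Section \ref{sec-app} deduces Theorems \ref{thm-hopf}, \ref{thm-stable}, and \ref{thm-homotopy}.

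We close the introduction with some conventions. For a locally Lipschitz map on an open set, $\Lip(f)$ is the essential supremum of the operator norm of $df$. Forms carry the Euclidean norm. Constants $C$ may depend on $n$, $Y$, and $\Theta$, and may change between occurrences. We write $\T^n:=\R^n/\Z^n$. A diffeomorphism $\phi$ of a manifold is \emph{$\eps$-mild} if $\Lip(\phi)\le1+\eps$ and $\dist(\phi(x),x)\le\eps$ for all $x$. The weak-$*$ topology is metrizable on bounded sets of forms, which justifies our diagonal arguments.

\section{Preliminaries}\label{sec-pre}

This section collects the properties of bounded closed forms and of the cell function that are needed later.

We use Whitney's theory of flat forms \cite[Chapters IX and X]{w57}. If $\alpha$ and $d\alpha$ are bounded and $\Lip(\phi)<\infty$, then $\phi^*\alpha$ is well defined. The pull-back is local and functorial, commutes with $d$, and satisfies $\|\phi^*\alpha\|_\infty\le C\Lip(\phi)^{\deg\alpha}\|\alpha\|_\infty$. It is given almost everywhere by the usual formula if $\alpha$ is continuous or $\phi$ is a smooth submersion. Such forms can be integrated over Lipschitz chains, and the theorems of Stokes and de Rham hold for them. For $\eta\in\cZ(U)$, put
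\[
\|\eta\|_{\flat,U}:=\inf\{\|\alpha\|_{L^\infty(U)}:d\alpha=\eta\}.
\]
We omit $U$ when it is a closed manifold. A bounded sequence that tends to zero in this norm tends to zero weakly.

\begin{lemma}\label{lem-forms}
\begin{enumerate}[{\rm(i)}]
\item Let $Q\subset\R^n$ be an open cube of side $r$, and let $p:=n+1$. Then
\[
\|\eta\|_{\flat,Q}\le Cr\Big(|Q|^{-1}\int_Q|\eta|^p\Big)^{1/p}\quad\text{for }\eta\in\cZ(Q).
\]
If $\eta_j\wto0$ in $\cZ(Q)$, then $\|\eta_j\|_{\flat,Q}\to0$. The latter also holds for exact forms on a closed manifold.
\item If $\omega_j\wto\omega$ in $\cZ(U)$ and $\phi:V\to U$ has $\Lip(\phi)<\infty$, then $\phi^*\omega_j\wto\phi^*\omega$.
\item Let $X$ be closed, and let $\delta>0$ be small in terms of $X$. If $\phi:X\to X$ is $2$-Lipschitz and moves points by at most $\delta$, then $\phi$ is homotopic to the identity and $\|\phi^*\omega-\omega\|_\flat\le C_X\delta\|\omega\|_\infty$ for $\omega\in\cZ(X)$.
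\end{enumerate}
\end{lemma}

\begin{proof}
By \cite[Section 4]{il93}, there is a bounded linear operator $T:L^p(Q_0)\to W^{1,p}(Q_0)$ on forms with $dT\eta=\eta$ for closed $\eta$. On a closed manifold, Hodge theory gives such an operator for exact forms. Since $W^{1,p}$ embeds compactly in $L^\infty$, (i) follows. Assertion (ii) is local, and follows by pulling back the primitives given by (i). Assertion (iii) is the homotopy formula for the geodesic homotopy from the identity to $\phi$.
\end{proof}

For a sequence $\bL=\{L_j\}$ tending to infinity and $\omega\in\cZ(U)$, define
\[
\Lambda_\bL(\omega;U):=\inf\Big\{\limsup_{j\to\infty}\frac{\Lip(f_j)}{L_j}:\ f_j:U\to Y,\ J_{L_j}f_j\wto\omega\Big\}.
\]
When this infimum is finite, a diagonal argument shows that it is attained. Set
\[
\Lambda^-:=\inf_\bL\Lambda_\bL\quad\text{and}\quad\Lambda^+:=\sup_\bL\Lambda_\bL .
\]
Thus $\Lambda^-$ describes what can be achieved along some sequence of scales, and $\Lambda^+$ what can be achieved along every sequence. Note that $N_n(\xi)=\Lambda^-(\xi;Q_0)$.

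\begin{lemma}\label{lem-basic}
Let $\Lambda$ be any of $\Lambda_\bL$, $\Lambda^-$, and $\Lambda^+$.
\begin{enumerate}[{\rm(i)}]
\item $\|\omega\|_\infty\le\|\Theta\|_\infty\Lambda(\omega;U)^m$, and $\Lambda^\pm(t^m\omega;U)=t\Lambda^\pm(\omega;U)$ for $t>0$.
\item $\Lambda(\phi^*\omega;V)\le\Lip(\phi)\Lambda(\omega;U)$ for $\phi:V\to U$.
\item If $\omega_k\wto\omega$, then $\Lambda(\omega;U)\le\liminf_k\Lambda(\omega_k;U)$.
\item $N_n$ is lower semicontinuous, and $N_k(A^*\xi)\le\|A\|N_n(\xi)$ for every linear map $A:\R^k\to\R^n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assertion (i) follows from $|f^*\Theta|\le\|\Theta\|_\infty\Lip(f)^m$ and $J_Lf=t^mJ_{tL}f$. For (ii), compose with $\phi$ and use Lemma \ref{lem-forms}(ii). Diagonal arguments give (iii) for $\Lambda_\bL$ and $\Lambda^-$, and taking a supremum gives it for $\Lambda^+$.

By (i) and (ii), the numbers $\Lambda^\pm$ do not change when the domain is rescaled and translated and the coefficients of the form are kept. Hence $\Lambda^-(\xi;U)=N_n(\xi)$ for every bounded convex open set $U\subset\R^n$. Now (iv) follows from (ii) and (iii).
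\end{proof}

A \emph{smooth cubulation} of a compact manifold $M$ is a decomposition into finitely many cubes that meet along faces. Each cube is required to be the image of $[0,1]^n$ under a smooth embedding of a neighborhood of $[0,1]^n$, and the identifications of faces are required to be isometries. A closed manifold has smooth cubulations of arbitrarily small mesh. Indeed, take a fine smooth triangulation and split each simplex into the sets $\{x_v=\max_wx_w\}$, with coordinates $x_w/x_v$, where the $x_w$ are barycentric coordinates. We write $M_k$ for the complex obtained by cutting each cube into $k^n$ equal cubes.

\section{The $\Gamma$-Liminf Inequality}\label{sec-inf}

The following proposition contains Theorem \ref{thm-gamma}(i).

\begin{proposition}\label{prop-inf}
For every $\omega\in\cZ(U)$, one has $\Psi(\omega)\le\Lambda^-(\omega;U)$.
\end{proposition}

\begin{proof}
Let $x$ be a Lebesgue point of $\omega$. Identify $T_xU$ isometrically with $\R^n$, and let $\phi_r(z):=\exp_x(rz)$ for $z\in Q_0$. As $r\to0$, the forms $r^{-m}\phi_r^*\omega$ are bounded and converge in $L^1(Q_0)$ to the constant form $\omega(x)$. Also $\Lip(\phi_r)/r\to1$. Lemma \ref{lem-basic} gives
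\[
N_n(\omega(x))\le\liminf_{r\to0}\Lambda^-(r^{-m}\phi_r^*\omega;Q_0)\le\Lambda^-(\omega;U).\qedhere
\]
\end{proof}

\section{Pasting Maps without Loss}\label{sec-glue}

The goal of this section is the following local-to-global principle.

\begin{proposition}\label{prop-glue}
Let $X$, $\omega$, $\bL=\{L_j\}$, and $a_j$ be as in Theorem \ref{thm-gamma}{\rm(ii)}. Let $Q_1,\dots,Q_s$ be the open cubes of a smooth cubulation of $X$, and assume that $\Lambda_\bL(\omega;Q_i)\le\lambda<\infty$ for all $i$. Then the conclusion of Theorem \ref{thm-gamma}{\rm(ii)} holds with $\lambda$ in place of $\Psi(\omega)$.
\end{proposition}

We first state two lemmas and derive Proposition \ref{prop-glue} from them. Their proofs are given in Subsections \ref{sub-wall} and \ref{sub-ext}.

\begin{lemma}\label{lem-wall}
Let $M$ be a connected Riemannian manifold without boundary, with $\dim M\ge2$. Let $W$ be a finite union of compact subsets of smooth hypersurfaces of $M$. For any $\eps,\kappa>0$, there are a compactly supported $\eps$-mild diffeomorphism $\phi$ of $M$ and a neighborhood $W'$ of $W$ such that $\|d\phi\|\le\kappa$ on $\phi^{-1}(W')$.
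\end{lemma}

The second lemma is essentially a special case of Manin's shadowing principle \cite{m19}. We give a direct proof by the method of \cite{fw13,cdmw18}.

\begin{lemma}\label{lem-ext}
Let $M$ be a smoothly cubulated compact Riemannian manifold of admissible dimension $n$, possibly with boundary, and let $B\ge1$. There is a constant $C$, depending only on $M$, its cubulation, $Y$, $\Theta$, and $B$, with the following property.

Let $L\ge1$, let $k:=\lceil L\rceil$, and let $A$ be a subcomplex of $M_k$. Let $F_0:M\to Y$ be a Lipschitz map that is $BL$-Lipschitz on the cells of $A$. Let $\eta$ be a closed $m$-form on a neighborhood of $M$ with $\|\eta\|_\infty\le B$. Assume that the cellular cochain
\begin{equation}\label{eq-cochain}
\sigma\longmapsto\int_\sigma(L^m\eta-F_0^*\Theta)
\end{equation}
is the coboundary of a real cochain that vanishes on $A$. Then there is a $CL$-Lipschitz map $F:M\to Y$ with $F=F_0$ on $A$ and $F^*[\Theta]=F_0^*[\Theta]$. Outside the Hopf case, $F$ is homotopic to $F_0$. Moreover, for any sequence of such data with the same $M$ and $B$ and with $L\to\infty$, one has $J_LF-\eta\wto0$.
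\end{lemma}

\subsection{Proof of Proposition \ref{prop-glue}}

Choose $f_{i,j}:Q_i\to Y$ with $J_{L_j}f_{i,j}\wto\omega$ on $Q_i$ and $\limsup_j\Lip(f_{i,j})/L_j\le\lambda$. Adding small smooth closed forms to $\omega$, we obtain forms $\omega_j$ that represent $L_j^{-m}a_j^*[\Theta]$ and tend to $\omega$ in $L^\infty$. By Lemma \ref{lem-forms}(i),
\[
J_{L_j}f_{i,j}-\omega_j=d\alpha_{i,j}\quad\text{on }Q_i,\qquad\|\alpha_{i,j}\|_\infty\le\theta_j\to0 .
\]
We may enlarge $\theta_j$ so that $\theta_jL_j\to\infty$. It suffices to treat large $j$.

In the rest of this paragraph, distances are measured in the coordinates of the cubes. Choose $\chi_{i,j}\in C_c^\infty(Q_i;[0,1])$ equal to $1$ at distance at least $\theta_j$ from $\partial Q_i$, with $|d\chi_{i,j}|\le C/\theta_j$. The forms
\[
\eta_j:=\omega_j+\sum_id(\chi_{i,j}\alpha_{i,j})
\]
are uniformly bounded, are cohomologous to $\omega_j$, and tend weakly to $\omega$. In each $Q_i$, take a concentric closed cube made of cells of $X_{\lceil L_j\rceil}$ whose distance from $\partial Q_i$ lies in $[2\theta_j,3\theta_j]$. Let $A_j$ be the union of these cubes. Then $\eta_j=J_{L_j}f_{i,j}$ near $A_j\cap Q_i$.

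The components of $A_j$ are contractible. By homotopy extension, $a_j$ therefore contains a Lipschitz map $F_{0,j}$ that equals $f_{i,j}$ on $A_j\cap Q_i$ for every $i$. The corresponding cochain \eqref{eq-cochain} is a coboundary and vanishes on $A_j$. Since $H^{m-1}(A_j;\R)=0$, it is the coboundary of a cochain vanishing on $A_j$. Lemma \ref{lem-ext} gives maps $F_j$ such that
\[
F_j=F_{0,j}\ \text{on }A_j,\qquad\Lip(F_j)\le C_1L_j,\qquad J_{L_j}F_j\wto\omega,
\]
with $C_1$ independent of $j$.

Fix a small $\eps>0$. Apply Lemma \ref{lem-wall} to $W:=\bigcup_i\partial Q_i$ with $\kappa:=\eps/C_1$. For large $j$, the complement of the interior of $A_j$ lies in $W'$. Hence
\[
\Lip(F_j\circ\phi)\le\max\Big\{(1+\eps)\max_i\Lip(f_{i,j}),\ \eps L_j\Big\}.
\]
Also $F_j\circ\phi$ is homotopic to $F_j$, and $J_{L_j}(F_j\circ\phi)\wto\phi^*\omega$. By Lemma \ref{lem-forms}(iii), $\phi^*\omega\wto\omega$ as $\eps\to0$. A diagonal argument finishes the proof.\qed

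\begin{corollary}\label{cor-local}
Let $n\ge m$ be admissible.
\begin{enumerate}[{\rm(i)}]
\item There is $c_0>0$ such that $\Lambda^+(\omega;Q)\le1$ whenever $Q\subset\R^n$ is an open cube and $\omega$ is closed with $|\omega|\le c_0$ near $\overline Q$. In particular, $N_n(\xi)\le1$ if $|\xi|\le c_0$.
\item Let $\omega\in\cZ(\T^n)$ be exact. If every point has a neighborhood $U$ with $\Lambda^+(\omega;U)\le\lambda$, then $\Lambda^+(\omega;\T^n)\le\lambda$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (i), rescale $Q$ to $Q_0$. Apply Lemma \ref{lem-ext} with $B=1$, $A=\emptyset$, and $F_0$ constant, and then use homogeneity. For (ii), apply Proposition \ref{prop-glue} to a fine cubulation, with every $a_j$ trivial.
\end{proof}

\subsection{Proof of Lemma \ref{lem-wall}}\label{sub-wall}

Near a compact subset of a two-sided hypersurface $\Sigma$, we use Fermi coordinates $(p,t)\in\Sigma\times\R$. In them the metric is $g_\Sigma+dt^2+O(|t|)$.

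\emph{Step 1: squeezing.} Let $K\subset\Sigma$ be compact and $\delta,\tau\in(0,1)$. We claim that there is a compactly supported $\tau$-mild diffeomorphism $\nu$ with $\nu(p,t)=(p,\delta t)$ near $K$. Take $\chi\in C_c^\infty(\Sigma;[0,1])$ equal to $1$ near $K$. Take $b\in C_c^\infty(\R)$ with $b(v)=(\delta-1)v$ near $0$ and $\delta-1\le b'\le\tau/2$. Set
\[
\nu(p,t):=(p,\ t+\rho\chi(p)b(t/\rho)).
\]
This map is increasing in $t$, and its differential is $\operatorname{diag}(I,1+\chi b')+O(\rho)$. So it has the required properties for small $\rho$.

\emph{Step 2: flattening one function.} Let $S\subset\Sigma$ be compact, and let $h$ be a smooth function near $S$ such that $h_0:=h|_\Sigma$ has no critical point on $S$. We claim that, for any $\eps,\kappa>0$, there is a compactly supported $\eps$-mild diffeomorphism $\phi$ with
\begin{equation}\label{eq-flat}
|d(h\circ\phi)|\le\kappa\quad\text{on }\phi^{-1}(S).
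\end{equation}

Take $\chi\in C_c^\infty(\Sigma;[0,1])$ equal to $1$ near $S$ and supported where $dh_0\neq0$. Let $D:=1+\max_{\supp\chi}|dh|$, and let $\gamma_s$ be the flow of $\chi\nabla h_0/|\nabla h_0|^2$ on $\Sigma$. Then $h_0(\gamma_s(p))=h_0(p)+s$ for $p$ near $S$ and small $s$.

Fix a small $\tau>0$. Choose a smooth $1$-periodic function $a$ with $\tau-1\le a'\le\tau$ and with $a'=\tau-1$ near the zeros of $\cos2\pi u$. Put $z(u):=R\sin2\pi u$, with $R$ so large that, for every $u$,
\begin{equation}\label{eq-alt}
1+a'(u)=\tau\quad\text{or}\quad|z'(u)|\ge1/\tau .
\end{equation}
Choose $\delta\in(0,\tau)$ with $\delta D\|z'\|_\infty\le\tau$. Let $\nu$ be given by Step 1 for $K=\supp\chi$.

Next, choose $\beta\in C_c^\infty(\R;[0,1])$ equal to $1$ on $[-2R,2R]$ and with $\|\beta'\|_\infty$ small. Then choose $\rho>0$ small. Writing $u:=h_0(p)/\rho$, define
\[
\zeta(p,t):=\Big(\gamma_{\rho a(u)\beta(t/\rho)}(p),\ t-\rho\chi(p)z(u)\beta(t/\rho)\Big)
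\]
for $p\in\supp\chi$ and small $t$, and let $\zeta$ be the identity elsewhere. Up to an error that we can make as small as we wish by the choices of $\beta$ and $\rho$, the differential of $\zeta$ is
\[
\begin{pmatrix}I+\chi\beta a'(u)P&0\\-\chi\beta z'(u)\,dh_0&1\end{pmatrix}.
\]
Here $P$ is the orthogonal projection onto the direction of $\nabla h_0$. The upper left block is symmetric with eigenvalues in $[\tau,1+\tau]$. Hence $\zeta$ is a local diffeomorphism. It preserves a thin compact tube around $\supp\chi$ and is the identity outside this tube. So it is a covering with one sheet, that is, a diffeomorphism.

For small $\rho$, we have $\nu(p,t)=(p,\delta t)$ on this tube. Composition with $\nu$ therefore multiplies the last row of the matrix by $\delta$, after which that row has norm at most $2\tau$. It follows that $\nu\circ\zeta$ is $4\tau$-mild.

Put $S':=\zeta^{-1}(S)=(\nu\circ\zeta)^{-1}(S)$. At points of $S'$ we have $\chi=1$ and $|t|\le R\rho$. Thus, near $S'$, the hypersurface $\Sigma':=\zeta^{-1}(\Sigma)$ is the graph $t=\rho z(u)$, and on this graph
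\[
h\circ\nu\circ\zeta=h_0(p)+\rho a(u).
\]
A tangent vector to the graph has the form $w=(v,z'(u)dh_0(v))$. It satisfies
\[
|w|\ge\tfrac12\max\{|v|,\ |z'(u)||dh_0(v)|\}\quad\text{and}\quad d(h\circ\nu\circ\zeta)(w)=(1+a'(u))\,dh_0(v).
\]
In either case of \eqref{eq-alt}, we obtain $|d(h\circ\nu\circ\zeta)(w)|\le4D\tau|w|$.

Finally, let $\nu'$ be given by Step 1 for $\Sigma'$, $K=S'$, and $\delta=\tau$. Put $\phi:=\nu\circ\zeta\circ\nu'$. On $\phi^{-1}(S)=S'$, the derivative of $h\circ\phi$ along $\Sigma'$ is at most $4D\tau$, and its normal derivative is at most $\tau(1+4\tau)D$. For small $\tau$, the map $\phi$ is $\eps$-mild and satisfies \eqref{eq-flat}.

\emph{Step 3: conclusion.} Write $W$ as a finite union of compact sets $S$, each lying in a two-sided hypersurface and in a chart. After a linear change of coordinates, we may assume that every coordinate function $h$ of the chart satisfies the hypothesis of Step 2 on $S$.

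We treat the finitely many pairs $(S,h)$ in turn. If $\phi$ has been constructed for the earlier pairs, apply Step 2 to $(\phi^{-1}(S),h\circ\phi)$ to get $\phi'$, and replace $\phi$ by $\phi\circ\phi'$. The earlier estimates \eqref{eq-flat} persist up to the factor $\Lip(\phi')\le2$. With small enough parameters at each stage, the final map is $\eps$-mild and has $\|d\phi\|<\kappa$ on $\phi^{-1}(W)$. Take $W':=\phi(\{\|d\phi\|<\kappa\})$.\qed

\subsection{Proof of Lemma \ref{lem-ext}}\label{sub-ext}

We begin with a compactness statement.

\smallskip
$(*)$ For any $j$ and $B$ there is $B'$ with the following property. If $g:[0,1]^j\to Y$ is Lipschitz and is $B$-Lipschitz on each boundary face, then its boundary values have a $B'$-Lipschitz extension $g'$. One can take $g'$ homotopic to $g$ relative to the boundary if $\pi_j(Y)$ is finite, or if $j=m$ and $|\int g^*\Theta|\le B$.
\smallskip

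Indeed, by the Arzel\`a--Ascoli theorem, each of the boundary maps in question is uniformly close to one of finitely many of them. Inserting a geodesic homotopy in a collar reduces $(*)$ to these finitely many boundary maps. When $j=m$, this changes the integral by a bounded amount. For each of them, only finitely many relative homotopy classes are needed, and we choose a Lipschitz representative of each.

Multiply all distances in $M$ by $k$, so that the cells of $M_k$ are uniformly bi-Lipschitz to unit cubes. In this proof, ``bounded'' means bounded by a constant with the dependence allowed in the lemma. The cochain $c(\sigma):=L^m\int_\sigma\eta$ is bounded. For a Lipschitz map $F$, write $c_F(\sigma):=\int_\sigma F^*\Theta$. All homotopies below are Lipschitz and stationary on $A$, and are extended from a skeleton to $M$ by homotopy extension. By Stokes' theorem, they change $c_F$ by the coboundary of a cochain vanishing on $A$.

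We have $\pi_j(Y)=0$ for $j<m$. Applying $(*)$ skeleton by skeleton, we deform $F_0$ to a map $F_1$ with bounded Lipschitz constant on the cells of dimension less than $m$. Write $c-c_{F_1}=\delta b$ with $b=0$ on $A$. Round $b$ to an integer cochain $q$ that vanishes on $A$ and satisfies $|b-q|\le\frac12$.

Since $\pi_m(Y)=\Z$, on each $(m-1)$-cell $\sigma$ there is a homotopy from $F_1|_\sigma$ to itself, stationary on $\partial\sigma$, over which $\Theta$ has any prescribed integer integral. Prescribing $\pm q(\sigma)$, we obtain a map $F_2$ that equals $F_1$ on the $(m-1)$-skeleton and has $c_{F_2}=c_{F_1}+\delta q$. Then
\begin{equation}\label{eq-round}
c-c_{F_2}=\delta(b-q),
\end{equation}
so $c_{F_2}$ is bounded.

We now apply $(*)$ successively to the cells of dimension $m,\dots,n$ outside $A$. By Serre's theorem \cite{s53}, $\pi_j(Y)$ is finite for $m<j\le n$, except for $j=n$ in the Hopf case. So each replacement is a homotopy, except possibly on the top cells in the Hopf case, where we just substitute $g'$ for $g$. The resulting map $F$ has bounded Lipschitz constant, and $c_F=c_{F_2}$. This proves all assertions except the last.

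Return to the original scale, work in one cube $[0,1]^n$ of the cubulation, and put $\gamma:=J_LF-\eta$. This is a bounded closed form. An $m$-dimensional coordinate rectangle $R$ made of cells has at most $2mk^{m-1}$ cells in its boundary. Hence \eqref{eq-round} gives $|\int_R\gamma|\le C/L$. An arbitrary $m$-dimensional coordinate rectangle differs from such an $R$ by a boundary plus a chain of mass at most $C/L$, so the same bound holds for it. By Fubini's theorem, every coefficient of $\gamma$ has integral $O(1/L)$ over every box. Therefore $\gamma\wto0$.\qed

\section{The $\Gamma$-Limsup Inequality}\label{sec-sup}

The main work of this section is the following local upper bound. Theorem \ref{thm-gamma}(ii) is deduced from it in Subsection \ref{sub-end}.

\begin{theorem}\label{thm-sup}
Let $n$ be admissible, let $Q\subset\R^n$ be an open cube, and let $\omega\in\cZ(Q)$. Then $\Lambda^+(\omega;Q)\le\Psi(\omega)$.
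\end{theorem}

Subsection \ref{sub-const} treats constant forms, and Subsection \ref{sub-two} provides two ways of modifying a form. In both, $n\ge m$ is admissible. The induction on $n$ is carried out in Subsection \ref{sub-ind}.

\subsection{Constant Forms}\label{sub-const}

\begin{lemma}\label{lem-const}
For every constant $m$-form $\xi$, one has $\Lambda^+(\xi;Q_0)=N_n(\xi)$.
\end{lemma}

\begin{proof}
We first check that every class $\sum_I2d_I[dx_I]$ with $d_I\in\Z$ equals $a^*[\Theta]$ for some $a\in[\T^n,Y]$. For a set $I$ of $m$ indices, project $\T^n$ onto the corresponding torus $\T^m$. Compose with a map $\T^m\to Y$ of given degree that is constant outside a small ball centered at $(t_I,\dots,t_I)$. This realizes any integer multiple of $[dx_I]$.

If $n\le2m-1$, any two index sets meet. For distinct $t_I$ and small balls, these maps then have disjoint supports and can be combined. If $m$ is odd, the map $(x,y)\mapsto y-2\langle x,y\rangle x$ from $S^m\times S^m$ to $S^m$ has bidegree $(\pm2,-1)$. The set of realized classes is also symmetric. So it contains $2u+v$ whenever it contains $u$ and $v$, which again proves the assertion.

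Let $\lambda>N_n(\xi)$, and choose $\bL$ with $\Lambda_\bL(\xi;Q_0)<\lambda$. By the above, there are $a_j\in[\T^n,Y]$ with $L_j^{-m}a_j^*[\Theta]\to[\xi]$. Apply Proposition \ref{prop-glue} to $\T^n$ cut into $3^n$ cubes. We obtain $\Z^n$-periodic maps $f_j:\R^n\to Y$ with $\limsup_j\Lip(f_j)/L_j\le\lambda$, such that the mean values $\xi_j$ of $J_{L_j}f_j$ tend to $\xi$.

Fix $j$, and for $L>0$ put $g_L(x):=f_j(Lx/L_j)$. As $L\to\infty$,
\[
J_Lg_L(x)=(J_{L_j}f_j)(Lx/L_j)\wto\xi_j .
\]
Hence $\Lambda^+(\xi_j;Q_0)\le\Lip(f_j)/L_j$. Lower semicontinuity gives $\Lambda^+(\xi;Q_0)\le\lambda$, and the lemma follows.
\end{proof}

\subsection{Two Modifications of Forms}\label{sub-two}

For $1/r\in\mathbb N$, an \emph{$r$-cube} is an open cube of the standard grid of side $r$ in $\T^n$. Let $c_0$ be as in Corollary \ref{cor-local}.

\begin{lemma}\label{lem-patch}
For $B\ge1$ and $\eps\in(0,\frac14)$, there is $\theta>0$ with the following property. Let $r$ be small, and let $\omega\in\cZ(\T^n)$ be exact with $\|\omega\|_\infty\le B$. For each $r$-cube $Q$, let $\omega_Q\in\cZ(Q)$ satisfy
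\[
\|\omega_Q\|_\infty\le B\quad\text{and}\quad\|\omega_Q-\omega\|_{\flat,Q}\le\theta r .
\]
Then there are an exact form $\omega'\in\cZ(\T^n)$ and a $(1+\eps)$-Lipschitz diffeomorphism $\phi$ of $\T^n$, moving points by at most $r$, such that
\[
\|\omega'\|_\infty\le C_B\quad\text{and}\quad\|\omega'-\omega\|_\flat\le C_Br .
\]
Moreover, every point has a neighborhood $U$ on which one of the following holds:
\begin{enumerate}[{\rm(a)}]
\item $|\omega'|\le c_0$;
\item $\phi(U)$ lies in an $r$-cube $Q$, and $\omega'=\phi^*\omega_Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
For the moment, let $\theta\in(0,\frac18)$ be arbitrary. Write $\omega_Q-\omega=d\alpha_Q$ with $|\alpha_Q|\le2\theta r$. Take $\chi_Q\in C_c^\infty(Q;[0,1])$ equal to $1$ at distance at least $\theta r$ from $\partial Q$, with $|d\chi_Q|\le C/(\theta r)$. Then
\[
\widetilde\omega:=\omega+\sum_Qd(\chi_Q\alpha_Q)
\]
is bounded by a constant $B'$ that depends only on $B$ and $n$.

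Choose $\kappa>0$ with $\kappa^mB'\le c_0$. Apply Lemma \ref{lem-wall} to the union $W$ of the coordinate hypersurfaces $\{x_i=0\}$ of $\T^n$, and lift the resulting diffeomorphism to a map $\phi_1$ of $\R^n$ near the identity. Now fix $\theta$ so that $W'$ contains the $3\theta$-neighborhood of $W$. This choice depends only on $B$ and $\eps$.

Put $\phi(x):=r\phi_1(x/r)$ and $\omega':=\phi^*\widetilde\omega$. If $\phi(x)$ is at distance less than $2\theta r$ from the walls of the grid, then (a) holds near $x$. Otherwise (b) holds. The two norm bounds follow from $\|\widetilde\omega-\omega\|_\flat\le2\theta r$ and Lemma \ref{lem-forms}(iii).
\end{proof}

\begin{lemma}\label{lem-ma}
For $\eps,\kappa\in(0,1)$, there is $\delta>0$ with the following property. For every compact set $E\subset\T^n$ with $|E|<\delta$, there is an $\eps$-mild diffeomorphism $\psi$ of $\T^n$ such that $d\psi$ has a singular value less than $\kappa$ at every point of $\psi^{-1}(E)$.
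\end{lemma}

\begin{proof}
Put $t:=\eps/(2\sqrt n)$, and choose $\delta\in(0,\frac12)$ with $t(2\delta)^{-1/n}>1/\kappa$. Take a smooth positive function $\mu$ on $\T^n$ with mean one and with $\mu\ge1/(2\delta)$ on $E$. For every smooth positive $\mu$ with mean one, there is $v\in C^\infty(\T^n)$ such that
\[
I+D^2v>0\quad\text{and}\quad\det(I+D^2v)=\mu ;
\]
see \cite{l90} and \cite[Theorem 0.1]{cl04}. On each line in the $i$th direction, the periodic function $\partial_iv$ has a zero and has derivative greater than $-1$. Thus $|\partial_iv|\le1$.

The map $\Xi(x):=x+t\nabla v(x)$ is the gradient of a uniformly convex function on $\R^n$, because
\[
d\Xi=(1-t)I+t(I+D^2v)\ge(1-t)I .
\]
It commutes with integer translations, so it induces a diffeomorphism of $\T^n$. Its inverse $\psi$ is $\eps$-mild. On $E$, the largest eigenvalue of $d\Xi$ is at least $t\mu^{1/n}>1/\kappa$, which proves the lemma.
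\end{proof}

\subsection{Proof of Theorem \ref{thm-sup}}\label{sub-ind}

We use induction on $n$. For $n<m$, the only $m$-form is zero and there is nothing to prove. Let $n\ge m$ be admissible, and assume the theorem in dimension $n-1$.

By homogeneity, it suffices to show that $\Psi(\omega)\le1$ implies $\Lambda^+(\omega;Q)\le1$. We may take $Q=(0,\frac12)^n$. After a slight dilation, which lower semicontinuity permits, we may also assume that $\omega$ is defined on a larger cube and satisfies $\Psi(\omega)\le1$ there. Pull $\omega$ back by the folding map $\T^n\to\overline Q$, which is a piecewise isometry. This reduces the theorem to the implication
\begin{equation}\label{eq-goal}
\omega\in\cZ(\T^n)\text{ is exact and }\Psi(\omega)\le1\quad\Longrightarrow\quad\Lambda^+(\omega;\T^n)\le1 .
\end{equation}

Let $B:=\max\{1,2^m\|\Theta\|_\infty\}$. By Lemma \ref{lem-basic}(i), $N_n(\xi)\le2$ implies $|\xi|\le B$. Fix a small $\eps\in(0,\frac14)$, and put $\lambda:=(1+\eps)^2<2$. Let $\theta$ be given by Lemma \ref{lem-patch}, put $\kappa:=\theta/(2^m\sqrt nB)$, and let $\delta$ be given by Lemma \ref{lem-ma}.

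\emph{Step 1: replacing $\omega$ by constants off a small set.} Call an $r$-cube $Q$ \emph{good} if there is a constant form $\xi_Q$ with $N_n(\xi_Q)\le1$ and $\|\xi_Q-\omega\|_{\flat,Q}\le\theta r$. Call it \emph{bad} otherwise. Let $p:=n+1$. If $Q$ is bad, then Lemma \ref{lem-forms}(i), applied to $\omega-\omega(y)$, shows that
\[
|Q|^{-1}\int_Q|\omega(x)-\omega(y)|^p\,dx\ge(\theta/C)^p\quad\text{for almost every }y\in Q .
\]
On the other hand, since continuous forms are dense in $L^p$,
\[
\sum_Q|Q|^{-1}\int_Q\int_Q|\omega(x)-\omega(y)|^p\,dx\,dy\to0\quad\text{as }r\to0 .
\]
So we can fix $r$ so small that the bad cubes have total volume less than $3^{-n}\delta$ and that $C_Br\le\eps$.

Apply Lemma \ref{lem-patch} with $\omega_Q:=\xi_Q$ on good cubes and $\omega_Q:=\omega$ on bad cubes. We get an exact form $\omega_1$ and a diffeomorphism $\phi$. Let $E$ be the preimage under $\phi$ of the union of the closed bad cubes. Since $\phi$ moves points by at most $r$, we have $|E|<\delta$. By Lemma \ref{lem-basic}(iv) and Corollary \ref{cor-local}(i),
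\[
\Psi(\omega_1)\le1+\eps\quad\text{and}\quad\|\omega_1-\omega\|_\flat\le\eps .
\]
Moreover, every point outside $E$ has a neighborhood $U$ with $\Lambda^+(\omega_1;U)\le1+\eps$. This follows from Corollary \ref{cor-local}(i) in case (a), and from Lemmas \ref{lem-const} and \ref{lem-basic}(ii) in case (b).

\emph{Step 2: stretching the exceptional set.} Let $\psi$ be given by Lemma \ref{lem-ma} for $E$, and put $\omega_2:=\psi^*\omega_1$. Then $\omega_2$ is exact, and
\begin{equation}\label{eq-close}
\Psi(\omega_2)\le\lambda\quad\text{and}\quad\|\omega_2-\omega\|_\flat\le CB\eps .
\end{equation}
Every point of $\T^n$ has a neighborhood $U$ of one of two types:
\begin{enumerate}[(I)]
\item $\Lambda^+(\omega_2;U)\le\lambda$;
\item there is a constant unit vector $w$ with $|\iota_w\omega_2|\le2^m\kappa B$ almost everywhere in $U$.
\end{enumerate}
Indeed, type (I) occurs outside $\psi^{-1}(E)$ by Step 1. At a point of $\psi^{-1}(E)$, there is a unit vector $w$ with $|d\psi(w)|<\kappa$. This inequality persists nearby, which gives type (II).

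\emph{Step 3: using the induction hypothesis.} Let $\rho$ be so small that, for each $\rho$-cube $Q$, the concentric ball of radius $n\rho$ lies in a neighborhood of type (I) or (II). We claim that, for each such $Q$, there is $\omega_Q\in\cZ(Q)$ with
\begin{equation}\label{eq-claim}
\|\omega_Q\|_\infty\le B,\qquad\|\omega_Q-\omega_2\|_{\flat,Q}\le\theta\rho,\qquad\Lambda^+(\omega_Q;Q)\le\lambda .
\end{equation}
For type (I), take $\omega_Q:=\omega_2$.

For type (II), enclose $Q$ in a concentric cube $P\times I$ of side $\sqrt n\rho$, where the interval $I$ is parallel to $w$. In coordinates $(y,t)\in P\times I$, write
\[
\omega_2=\sigma_t+dt\wedge\tau_t,\qquad|\tau_t|\le2^m\kappa B,
\]
where $\sigma_t$ and $\tau_t$ are forms on $P$. Let $\pi(y,t):=y$. For almost every $s\in I$, the form $\sigma_s$ is closed and
\begin{equation}\label{eq-cartan}
\omega_2-\pi^*\sigma_s=d\Big(\int_s^t\tau_{t'}\,dt'\Big).
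\end{equation}
For smooth closed forms, this follows from $\partial_t\sigma_t=d_y\tau_t$. In general, mollify and pass to a subsequence that converges in $L^1(P)$ on almost every slice.

By Fubini's theorem and Lemma \ref{lem-basic}(iv), we can choose $s$ so that also $|\sigma_s|\le B$ and $N_{n-1}(\sigma_s)\le\lambda$ almost everywhere in $P$. The induction hypothesis gives $\Lambda^+(\sigma_s;P)\le\lambda$. Hence $\omega_Q:=\pi^*\sigma_s$ satisfies $\Lambda^+(\omega_Q;Q)\le\lambda$. The primitive in \eqref{eq-cartan} is bounded by $\sqrt n\rho\,2^m\kappa B=\theta\rho$. This proves \eqref{eq-claim}.

Apply Lemma \ref{lem-patch} to $\omega_2$ and these forms $\omega_Q$. We obtain an exact form $\omega_3$ such that every point has a neighborhood $U$ with $\Lambda^+(\omega_3;U)\le(1+\eps)\lambda$. Corollary \ref{cor-local}(ii) gives $\Lambda^+(\omega_3;\T^n)\le(1+\eps)^3$. As $\rho\to0$, we have $\omega_3\wto\omega_2$, and so $\Lambda^+(\omega_2;\T^n)\le(1+\eps)^3$. Finally, $\omega_2\wto\omega$ as $\eps\to0$, by \eqref{eq-close}. Lower semicontinuity now yields \eqref{eq-goal}.\qed

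\subsection{Proof of Theorem \ref{thm-gamma}}\label{sub-end}

Part (i) is Proposition \ref{prop-inf}. For (ii), let $\eps>0$. Each point of $X$ has a neighborhood $U$ that is mapped onto a Euclidean cube by a smooth $(1+\eps)$-bi-Lipschitz chart. Theorem \ref{thm-sup} and Lemma \ref{lem-basic} give $\Lambda^+(\omega;U)\le(1+\eps)^2\Psi(\omega)$. Apply Proposition \ref{prop-glue} to a smooth cubulation each of whose cubes lies in such a neighborhood. Then let $\eps\to0$ by a diagonal argument.\qed

\section{Growth of Homotopy Classes and Size of Homotopies}\label{sec-app}

We now derive the three applications. We shall use that $\Psi(t^m\omega)=t\Psi(\omega)$ for $t>0$, and that $\Psi(\omega)^m$ lies between two positive multiples of $\|\omega\|_\infty$. These facts follow from Lemma \ref{lem-basic}(i) and Corollary \ref{cor-local}(i).

\subsection{Proof of Theorem \ref{thm-hopf}}

All forms in $\cZ(X)$ are exact. By Theorem \ref{thm-gamma} with trivial classes $a_j$, we have $\Psi=\Lambda^-(\cdot;X)$. So $\{\Psi\le1\}$ is weakly compact. By Lemma \ref{lem-forms}(i), $\cH$ is continuous under weak convergence. Hence the maxima $h_\pm$ exist. They are positive because there are maps with Hopf invariants of both signs. We treat $h_+$, as the argument for $h_-$ is the same.

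Let $H(a_j)\to+\infty$, and define $L_j$ by $H(a_j)=h_+L_j^{2m}$. We must show that $\|a_j\|/L_j\to1$.

Suppose that, along a subsequence, there are $f_j\in a_j$ with $\Lip(f_j)\le\lambda L_j$. Passing to a further subsequence, we have $J_{L_j}f_j\wto\omega$ with $\Psi(\omega)\le\lambda$ and $\cH(\omega)=h_+$. By homogeneity, $\cH(\omega)\le\lambda^{2m}h_+$. Thus $\lambda\ge1$, and $\liminf_j\|a_j\|/L_j\ge1$.

For the upper bound, we recall Gromov's estimate \cite{g78}. For any $y\in Y$, each $b\in\pi_{2m-1}(Y)$ has a representative $(D^{2m-1},\partial D^{2m-1})\to(Y,y)$ with Lipschitz constant at most
\begin{equation}\label{eq-coarse}
C(1+|H(b)|)^{1/(2m)} .
\end{equation}
To see this, compose a fixed map of Hopf invariant $e$ with a self-map of $Y$ of degree $d$ and Lipschitz constant at most $Cd^{1/m}$. The result has Hopf invariant $ed^2$. By the four-square theorem, $\pm b$ is a sum of four such classes and an element of the finite group $\ker H$.

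Let $\omega$ attain $h_+$, and let $f_j$ be given by Theorem \ref{thm-gamma}(ii). Then $H([f_j])=(h_++o(1))L_j^{2m}$. So $b_j:=a_j-[f_j]$ satisfies $H(b_j)=o(L_j^{2m})$.

Fix $\eps>0$. There is a $(1+\eps)$-Lipschitz map $\chi:X\to X$, homotopic to the identity, that collapses a small ball $D$ to its center. Such a map is obtained by a radial deformation in normal coordinates. The map $f_j\circ\chi$ is constant on $D$. Replace it there by a rescaled representative of $b_j$, which by \eqref{eq-coarse} has Lipschitz constant $o(L_j)$. The new map lies in $a_j$ and is $(1+\eps+o(1))L_j$-Lipschitz. Hence $\|a_j\|/L_j\to1$.

It follows that, for every $\eps>0$ and all large $L$, the set $\{a:\|a\|\le L\}$ contains every class with $H(a)\in(1-\eps)L^{2m}[-h_-,h_+]$. It contains no class with $H(a)\notin(1+\eps)L^{2m}[-h_-,h_+]$. Each element of $e\Z$ is the Hopf invariant of exactly $\#\ker H$ classes. The formula for $G$ follows.\qed

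\subsection{Proof of Theorem \ref{thm-stable}}

The function $\Phi$ is finite, homogeneous, and positive away from $0$, by the properties of $\Psi$ recalled above. We claim that
\begin{equation}\label{eq-seq}
L_j\to\infty\ \text{ and }\ L_j^{-m}a_j^*[\Theta]\to c\quad\Longrightarrow\quad\|a_j\|/L_j\to\Phi(c).
\end{equation}
The upper bound is Theorem \ref{thm-gamma}(ii). For the lower bound, take almost optimal maps $f_j\in a_j$. Every weak limit point of $J_{L_j}f_j$ lies in the class $c$, so Theorem \ref{thm-gamma}(i) applies.

Let $c_k\to c$. Since $\mathcal L$ has full rank, \eqref{eq-seq} applied to $c_k$ gives $L_k\ge k$ and $a_k$ such that
\[
|L_k^{-m}a_k^*[\Theta]-c_k|<1/k\quad\text{and}\quad\big|\|a_k\|/L_k-\Phi(c_k)\big|<1/k .
\]
Applying \eqref{eq-seq} to $c$, we find that $\Phi(c_k)\to\Phi(c)$. So $\Phi$ is continuous.

Now use \eqref{eq-seq} with $L_j:=|a_j^*[\Theta]|^{1/m}$, together with compactness of the unit sphere of $H^m(X;\R)$. This shows that $\|a\|/\Phi(a^*[\Theta])\to1$. The set $\{\Phi\le1\}$ is compact, and its boundary has measure zero by homogeneity. Counting the points of $\mathcal L$ in its dilates by $(1\pm\eps)L^m$ gives the formula for $G$.\qed

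\subsection{Proof of Theorem \ref{thm-homotopy}}

Here $X$ is as in Theorem \ref{thm-homotopy}. Thus $n+1$ is admissible, and $H^{m-1}(X;\R)=0$. We first join maps whose pull-backs are weakly close.

\begin{lemma}\label{lem-short}
Let $L_j\to\infty$, and let $f_j,g_j:X\to Y$ be homotopic $(1+o(1))L_j$-Lipschitz maps with $J_{L_j}g_j-J_{L_j}f_j\wto0$. Then, for every $\eps>0$ and all large $j$, the maps $f_j$ and $g_j$ are homotopic through $(1+\eps)L_j$-Lipschitz maps.
\end{lemma}

\begin{proof}
By Lemma \ref{lem-forms}(i), we can write $J_{L_j}g_j-J_{L_j}f_j=d\alpha_j$ with $\|\alpha_j\|_\infty\le\theta_j\to0$. We may assume that $\theta_jL_j\to\infty$. Let $\chi_j(t)$ increase from $0$ to $1$ on $[-\theta_j,\theta_j]$, with $|\chi_j'|\le1/\theta_j$. The closed forms
\[
\eta_j:=J_{L_j}f_j+d(\chi_j\alpha_j)
\]
on $X\times\R$ are uniformly bounded.

Give $M:=X\times[-1,1]$ a product cubulation with $X\times\{0\}$ as a subcomplex. Choose a multiple $s_j$ of $1/\lceil L_j\rceil$ in $[2\theta_j,3\theta_j]$, and let $A_j:=\{(x,t)\in M:|t|\ge s_j\}$. Let $F_{0,j}:M\to Y$ be a Lipschitz map that equals $f_j$ for $t\le-s_j$ and $g_j$ for $t\ge s_j$. The cochain \eqref{eq-cochain} is a cocycle vanishing on $A_j$, and
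\[
H^m(M,A_j;\R)\cong H^{m-1}(X;\R)=0 .
\]
So Lemma \ref{lem-ext} gives $C_1L_j$-Lipschitz maps $F_j$ that equal $F_{0,j}$ on $A_j$.

Apply Lemma \ref{lem-wall} to $X\times\{0\}\subset X\times(-1,1)$, with $\eps/2$ in place of $\eps$ and with $\kappa:=1/C_1$. For large $j$, the map $F_j\circ\phi$ is $(1+\eps)L_j$-Lipschitz on $M$. It restricts to $f_j$ and $g_j$ at the two ends, so it is the required homotopy.
\end{proof}

Suppose that Theorem \ref{thm-homotopy} fails for some $\eps$. Then there are $L_j\to\infty$ and $L_j$-Lipschitz maps $f_j,g_j$ in a common class $a_j$ that are not homotopic through $(1+\eps)L_j$-Lipschitz maps. Along a subsequence, $J_{L_j}f_j\wto\omega_0$ and $J_{L_j}g_j\wto\omega_1$. Both limits lie in
\[
K:=\{\omega\in\cZ(X):[\omega]=c,\ \Psi(\omega)\le1\},\qquad c:=\lim_jL_j^{-m}a_j^*[\Theta].
\]
If $n>m$, then $c=0$, and $K$ is star-shaped about $0$. If $n=m$, then $N_n(\xi)$ is a multiple of $|\xi|^{1/m}$ by Lemma \ref{lem-basic}, and $K$ is convex. In both cases there is a path $\{\omega_s\}_{s\in[0,1]}$ in $K$ from $\omega_0$ to $\omega_1$ that is continuous in $L^\infty$.

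For each $s$, Theorem \ref{thm-gamma}(ii) gives $(1+o(1))L_j$-Lipschitz maps $u_j^s\in a_j$ with $J_{L_j}u_j^s\wto\omega_s$. We take $u_j^0=f_j$ and $u_j^1=g_j$. Write $s\sim s'$ if, for all large $j$, the maps $u_j^s$ and $u_j^{s'}$ are homotopic through $(1+\eps)L_j$-Lipschitz maps. This is an equivalence relation.

We claim that its classes are open. Otherwise there are $s_k\to s$ with $s_k\not\sim s$. For each $k$, there are then infinitely many $j$ for which $u_j^{s_k}$ and $u_j^s$ cannot be joined in this way. Choose such an index $j_k\ge k$ so large that $\Lip(u_{j_k}^{s_k})\le(1+1/k)L_{j_k}$ and that $J_{L_{j_k}}u_{j_k}^{s_k}$ is within $1/k$ of $\omega_{s_k}$, in a metric for the weak topology. The sequences $u_{j_k}^{s_k}$ and $u_{j_k}^s$ then contradict Lemma \ref{lem-short}.

Since $[0,1]$ is connected, we get $0\sim1$. This contradicts the choice of $f_j$ and $g_j$.\qed

\subsection{The Exceptional Dimension $n=2m-1$}

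In the Hopf case, the value of $\cH$ is preserved along homotopies, and this extra constraint can disconnect the set of limiting forms. Let $e_1,e_2,e_3$ be a left-invariant orthonormal coframe on the unit sphere $S^3$ with $de_1=2e_2\wedge e_3$ and cyclically. Let $X_s$ be $S^3$ with the Berger metric $s^2e_1^2+e_2^2+e_3^2$.

\begin{proposition}\label{prop-berger}
Let $Y$ be the round $S^2$, let $s<1$ be close to $1$, and let $1<\lambda<s^{-1/2}$. For any $L_j\to\infty$, there are homotopic $(1+o(1))L_j$-Lipschitz maps $f_j,g_j:X_s\to Y$ that, for large $j$, are not homotopic through $\lambda L_j$-Lipschitz maps.
\end{proposition}

\begin{proof}
On the round $S^3$, the least positive eigenvalue of $*d$ on coexact $1$-forms is $2$, with multiplicity three, and the next one is $3$; see \cite{b19}. On $X_s$, the forms $e_1,e_2,e_3$ are eigenforms with eigenvalues $2s$, $2/s$, $2/s$. The eigenvalues depend continuously on the metric, so these are the three least positive ones when $s$ is close to $1$. Expanding in eigenforms, we obtain
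\begin{equation}\label{eq-gap}
\cH(\omega)\le\tfrac s2\|\omega\|_{L^2}^2\quad\text{if }\omega\in\cZ(X_s)\text{ is orthogonal to }e_2\wedge e_3 .
\end{equation}

The group $O(3)$ acts transitively on unit $2$-forms in $\R^3$. Hence $N_3(\xi)=(|\xi|/c_*)^{1/2}$ for some $c_*\in(0,\infty)$. Put $\omega_0:=c_*e_2\wedge e_3$ and $V:=\vol(X_s)$. Then $\Psi(\omega_0)=1$ and $\cH(\omega_0)=c_*^2V/(2s)$.

Take $\Theta$ to be the normalized area form, and let $f_j$ be given by Theorem \ref{thm-gamma}(ii) for $\omega_0$. Let $g_j$ be $f_j$ followed by a reflection of $Y$. Then $g_j^*\Theta=-f_j^*\Theta$. So $f_j$ and $g_j$ have the same Hopf invariant and are homotopic.

Suppose that, along a subsequence, they are homotopic through $\lambda L_j$-Lipschitz maps. By weak continuity of Jacobians, the $L^2$ product of the pull-back of $\Theta$ with $\omega_0$ varies continuously along the homotopy. It has opposite values at the two ends, so it vanishes at some map $u_j$ of the homotopy. Let $\omega$ be a weak limit point of $J_{L_j}u_j$. Then $\omega$ is orthogonal to $\omega_0$ and $\cH(\omega)=\cH(\omega_0)$. Also $|\omega|\le c_*\lambda^2$ by Theorem \ref{thm-gamma}(i). Now \eqref{eq-gap} gives $1/(2s)\le s\lambda^4/2$, contrary to $\lambda<s^{-1/2}$.
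\end{proof}

\begin{thebibliography}{99}\small

\bibitem{acp05} G. Alberti, M. Cs\"ornyei and D. Preiss, Structure of null sets in the plane and applications, in: European Congress of Mathematics, Eur. Math. Soc., Z\"urich, 2005, 3--22.

\bibitem{b19} C. B\"ar, The curl operator on odd-dimensional manifolds, J. Math. Phys. 60 (2019), 031501.

\bibitem{b18} A. Berdnikov, Lipschitz homotopies of mappings from 3-sphere to 2-sphere, arXiv:1811.02606.

\bibitem{bgm24} A. Berdnikov, L. Guth and F. Manin, Degrees of maps and multiscale geometry, Forum Math. Pi 12 (2024), e2.

\bibitem{bm22} A. Berdnikov and F. Manin, Scalable spaces, Invent. Math. 229 (2022), 1055--1100.

\bibitem{bmw25} J. Block, F. Manin and S. Weinberger, Persistent homology of function spaces, arXiv:2505.16907.

\bibitem{cl04} L. Caffarelli and Y. Y. Li, A Liouville theorem for solutions of the Monge--Amp\`ere equation with periodic data, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 21 (2004), 97--120.

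\bibitem{cdmw18} G. R. Chambers, D. Dotterrer, F. Manin and S. Weinberger, Quantitative null-cobordism, J. Amer. Math. Soc. 31 (2018), 1165--1203.

\bibitem{cmw18} G. R. Chambers, F. Manin and S. Weinberger, Quantitative nullhomotopy and rational homotopy type, Geom. Funct. Anal. 28 (2018), 563--588.

\bibitem{dm26} L. De Masi and A. Marchese, Lipschitz solvability of prescribed Jacobian and divergence for singular measures, arXiv:2603.28912.

\bibitem{fw13} S. Ferry and S. Weinberger, Quantitative algebraic topology and Lipschitz homotopy, Proc. Natl. Acad. Sci. USA 110 (2013), 19246--19250.

\bibitem{fk19} J. Fischer and O. Kneuss, Bi-Sobolev solutions to the prescribed Jacobian inequality in the plane with $L^p$ data, arXiv:1408.1587.

\bibitem{fm92} I. Fonseca and S. M\"uller, Quasi-convex integrands and lower semicontinuity in $L^1$, SIAM J. Math. Anal. 23 (1992), 1081--1098.

\bibitem{g78} M. Gromov, Homotopical effects of dilatation, J. Differential Geom. 13 (1978), 303--310.

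\bibitem{g99a} M. Gromov, Metric Structures for Riemannian and Non-Riemannian Spaces, Birkh\"auser, Boston, 1999.

\bibitem{g99b} M. Gromov, Quantitative homotopy theory, in: Prospects in Mathematics (Princeton, 1996), Amer. Math. Soc., Providence, 1999, 45--49.

\bibitem{gu08} L. Guth, Isoperimetric inequalities and rational homotopy invariants, arXiv:0802.3550.

\bibitem{il93} T. Iwaniec and A. Lutoborski, Integral estimates for null Lagrangians, Arch. Rational Mech. Anal. 125 (1993), 25--79.

\bibitem{k55} N. H. Kuiper, On $C^1$-isometric imbeddings. I, II, Indag. Math. 17 (1955), 545--556, 683--689.

\bibitem{l90} Y. Y. Li, Some existence results for fully nonlinear elliptic equations of Monge--Amp\`ere type, Comm. Pure Appl. Math. 43 (1990), 233--271.

\bibitem{lyyyz26} X. Lin, D. Yang, S. Yang, W. Yuan and Y. Zhang, Gamma-convergence of weak-type nonlocal functionals, arXiv preprint, October 2026.

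\bibitem{m19} F. Manin, Plato's cave and differential forms, Geom. Topol. 23 (2019), 3141--3202.

\bibitem{m20} F. Manin, A zoo of growth functions of mapping class sets, arXiv:1805.12575.

\bibitem{mw20} F. Manin and S. Weinberger, Integral and rational mapping classes, Duke Math. J. 169 (2020), 1943--1969.

\bibitem{nr13} A. Nabutovsky and R. Rotman, Length of geodesics and quantitative Morse theory on loop spaces, Geom. Funct. Anal. 23 (2013), 367--414.

\bibitem{n54} J. Nash, $C^1$ isometric imbeddings, Ann. of Math. (2) 60 (1954), 383--396.

\bibitem{n11} H.-M. Nguyen, $\Gamma$-convergence, Sobolev norms, and BV functions, Duke Math. J. 157 (2011), 495--533.

\bibitem{p25} P. Pansu, Th\'eorie de l'homotopie quantitative, S\'eminaire Bourbaki, Expos\'e 1232 (2025), arXiv:2503.20335.

\bibitem{s53} J.-P. Serre, Groupes d'homotopie et classes de groupes ab\'eliens, Ann. of Math. (2) 58 (1953), 258--294.

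\bibitem{sp49} E. Spanier, Borsuk's cohomotopy groups, Ann. of Math. (2) 50 (1949), 203--245.

\bibitem{w57} H. Whitney, Geometric Integration Theory, Princeton University Press, Princeton, 1957.

\end{thebibliography}

\end{document}
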